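# Functional calculus for contraction semigroups on classical and noncommutative $L_p$-spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the generator of every noncommutative diffusion semigroup has a bounded $H^\infty$-calculus on $L_p$, with the optimal angle $\arcsin|1-2/p|$. No positivity is assumed. This answers the main question of Junge, Le Merdy and Xu. The proof uses no dilation, and it also shows that the generator of every contraction semigroup on a classical $L_p$-space, $1<p<\infty$, has a bounded $H^\infty$-calculus of angle at most $\pi/2$. We show that $\pi/2$ cannot be lowered even for analytic semigroups, by constructing a bounded analytic semigroup on $L_p$ that is contractive for real times and fails maximal regularity.

## 1. Introduction

All spaces are complex. Let $\Sigma_\theta=\{z\ne0:|\arg z|<\theta\}$ for $0<\theta<\pi$. Let $H_0^\infty(\Sigma_\theta)$ be the space of bounded holomorphic functions on $\Sigma_\theta$ with power decay at $0$ and $\infty$. A sectorial operator $A$ of angle $\omega(A)<\theta$ has a *bounded $H^\infty(\Sigma_\theta)$-calculus* if
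$$\|m(A)\|\le C\|m\|_\infty,\qquad m\in H_0^\infty(\Sigma_\theta).$$
On a reflexive space, $X=\ker A\oplus\overline{\operatorname{ran}}\,A$, and on the second summand this estimate extends to all bounded holomorphic $m$. We write $\omega_H(A)$ for the infimum of such $\theta$. We write $\omega_R(A)$ for the infimum of those $\theta>\omega(A)$ for which $\{\lambda(\lambda-A)^{-1}:|\arg\lambda|\ge\theta\}$ is R-bounded.

Let $(\mathcal M,\tau)$ be a semifinite von Neumann algebra. Following [JLX], a *diffusion semigroup* is a weak\*-continuous semigroup of normal contractions $T_t:\mathcal M\to\mathcal M$ such that
$$\tau(T_t(x)y^*)=\tau(x\,T_t(y)^*),\qquad x,y\in\mathcal M\cap L_1(\mathcal M).$$
It induces a contraction semigroup $e^{-tA_p}$ on each $L_p(\mathcal M)$, $1\le p<\infty$. Put
$$\phi_p=\arcsin|1-2/p|.$$

### Previous results

For commutative $\mathcal M$, Cowling [Co], following Stein [St], proved $\omega_H(A_p)\le\pi|1/p-1/2|$. Carbonaro and Dragičević [CD] improved this to $\phi_p$, which is attained by the Ornstein–Uhlenbeck semigroup [GMMST]. The optimal angle for $\ell_q$-valued functions was found recently in [He].

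For noncommutative $\mathcal M$, Junge, Le Merdy and Xu proved R-sectoriality for positive diffusion semigroups and obtained the calculus for several families of examples. They singled out as "the most interesting general question" whether $A_p$ always has a bounded $H^\infty$-calculus [JLX, Introduction]. Jiao and Wang [JW] obtained Cowling's angle for unital completely positive diffusion semigroups on finite algebras, using the Markov dilation of Junge, Ricard and Shlyakhtenko.

On a single classical $L_p$-space, dilation and transference give the calculus for positive contraction semigroups, and more generally for contractively regular ones [HP, HNVW]. For arbitrary contraction semigroups, both the calculus and R-analyticity are posed as an open problem in [Fa, Problem 3]. On noncommutative $L_p$, even completely positive contractions need not have isometric dilations [JL].

### New results

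**Theorem A.** *For every diffusion semigroup on a semifinite von Neumann algebra and every $1<p<\infty$, the operator $A_p$ has a bounded $H^\infty(\Sigma_\theta)$-calculus for all $\theta>\phi_p$.*

The angle is optimal, since it is already optimal in the commutative case. Theorem A follows from a result about a single exponent. For an algebra without a trace, $L_p(\mathcal M)$ means Haagerup's space.

**Theorem B.** *Let $\mathcal M$ be any von Neumann algebra, let $1<p<\infty$, and let $T_t=e^{-tA}$ be a $C_0$-semigroup of contractions on $L_p(\mathcal M)$.*

1. *We have $\omega_R(A)\le\pi/2$. If the semigroup is analytic and contractive on $\Sigma_\psi$, where $0<\psi\le\pi/2$, then $\omega_R(A)\le\pi/2-\psi$ and $A$ has maximal regularity.*
2. *Assume one of the following:*
   - *(a) $\mathcal M$ is commutative;*
   - *(b) $p$ or its conjugate exponent $p'$ is an even integer;*
   - *(c) each $\mathrm{id}_{M_2}\otimes T_t$ is contractive on $L_p(M_2\otimes\mathcal M)$.*

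   *Then $A$ has a bounded $H^\infty(\Sigma_\theta)$-calculus for every $\theta>\pi/2$, with a constant depending only on $p$ and $\theta$.*

Contractivity on a sector is essential for the maximal regularity statement.

**Theorem C.** *For every $p\in(1,\infty)\setminus\{2\}$ there is a bounded analytic semigroup $e^{-tA}$ on $L_p(0,1)$, contractive for all $t\ge0$, such that*
$$\omega(A)<\omega_R(A)=\omega_H(A)=\pi/2 .$$
*In particular, $A$ does not have maximal regularity.*

Theorems B and C settle [Fa, Problem 3]. An operator with $\omega(A)<\omega_H(A)$ had been constructed on a closed subspace of $L_p$ in [KLW]; Theorem C gives one on $L_p$ itself. Section 5 also gives the optimal sector in the maximal inequality of [JW], and the calculus for nonsymmetric, nontracial quantum Markov semigroups.

Two questions are left open. We do not know whether (a)–(c) can be dropped from Theorem B. We also do not obtain multiplier estimates on the critical sector $\Sigma_{\phi_p}$ itself, which [CD] does in the commutative case.

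### Method and standard facts

As in Stein's approach to Littlewood–Paley theory [St], we measure the decrease of $\|x\|_p^p$ along the Poisson semigroup. We replace the square function by an integral of second differences of $\|x\|_p^p$. The geometry of $L_p$ enters through three inequalities that allow us to move the base point of a second difference (Proposition 2.1).

We use the basic theory of sectorial operators and R-boundedness [Ha1, HNVW], and the following facts for $1<p<\infty$.

**(F1)** $L_p(\mathcal M)$ is uniformly smooth and UMD. For $p\ge2$ it satisfies Clarkson's inequality $\|x+y\|^p+\|x-y\|^p\ge2\|x\|^p+2\|y\|^p$ [PX].

**(F2)** On a UMD space, the $H^\infty$-calculus and R-boundedness pass to adjoints [HNVW]. If $A$ has a bounded $H^\infty$-calculus of some angle, then $\omega_H(A)=\omega_R(A)$ [KW, §5]. The negative generator of a bounded analytic semigroup has maximal regularity on $\mathbb R_+$ if and only if $\omega_R(A)<\pi/2$ [We].

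**(F3)** For positive $a,b\in L_r(\mathcal M)$, $r\ge1$ and $0<\sigma\le1$, we have $\|a^\sigma-b^\sigma\|_{r/\sigma}\le\|a-b\|_r^\sigma$. This is the Birman–Koplienko–Solomyak inequality, in Kosaki's version for von Neumann algebras; see [Ri, §2].

**(F4)** (Haagerup reduction [HJX].) A $\sigma$-finite $\mathcal M$ is contained in an algebra $\mathcal R$ having an increasing sequence of finite tracial subalgebras $\mathcal R_k$. The algebras $\mathcal M$ and $\mathcal R_k$ are ranges of normal faithful conditional expectations. Consequently, their $L_p$-spaces embed isometrically in $L_p(\mathcal R)$, also after tensoring with $M_2$. The union of the $L_p(\mathcal R_k)$ is dense in $L_p(\mathcal R)$.

The hypotheses of Theorem B are invariant under duality. By (F2), it suffices to prove that theorem for $p\ge2$.

## 2. Second differences of the norm

In Sections 2–4 we fix $2\le p<\infty$ and write $X=L_p(\mathcal M)$ and $\Phi(x)=\|x\|^p$. Implicit constants depend only on $p$, and in Section 3 also on $\theta$.

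The function $\Phi$ is convex and $C^1$. Define $Jx\in X^*$ by $\Phi'(x)\xi=\operatorname{Re}\langle\xi,Jx\rangle$, and set
$$\Delta(x;\xi)=\tfrac12\big(\Phi(x+\xi)+\Phi(x-\xi)\big)-\Phi(x).$$
As a function of $\xi$, this is nonnegative, even and convex, and it vanishes at $0$. We use the same notation on $L_p(M_2\otimes\mathcal M)$.

Let $n_0=\lceil p\rceil$. Let $\mathcal F$ be the family of linear maps
$$\Lambda_j(x,w)=\begin{pmatrix}x&x\\ jw&0\end{pmatrix},\qquad \Lambda_j'(x,w)=\begin{pmatrix}x&jw\\ x&0\end{pmatrix},\qquad 1\le j\le n_0 .$$

**Proposition 2.1.** *For all $x,w,\xi,\eta,\zeta\in X$ and $\lambda\in\mathbb C$,*
$$\Delta(x+\eta;\lambda\xi)\lesssim(1+|\lambda|)^p\big(\Delta(x;\xi)+\Delta(x;\eta)\big),\tag{G1}$$
$$\Delta(x;\xi)\lesssim\sum_{\Lambda\in\mathcal F}\Delta\big(\Lambda(x,w);\Lambda(\zeta,\xi)\big).\tag{G2}$$
*If $\mathcal M$ is commutative or $p$ is an even integer, then also*
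$$\Delta(x;\xi)\lesssim\sum_{j=1}^{n_0}\Delta(x+jw;\xi).\tag{G3}$$

*Proof.* For $p=2$ we have $\Delta(x;\xi)=\|\xi\|^2$, and the assertions are trivial. Let $p>2$. Finitely many elements of $X$ are supported in a $\sigma$-finite corner of $\mathcal M$, and both sides of each inequality are norm continuous. By (F4) and density, we may assume that $\mathcal M$ has a normal faithful finite trace $\tau$ and that all the elements are bounded.

Put $\gamma=p/2-1$. Write $\gamma=d+\sigma$ with an integer $d\ge0$ and $0<\sigma\le1$. Define
$$W(x;\xi)=\big\|\xi|x|^\gamma\big\|_2^2+\big\||x^*|^\gamma\xi\big\|_2^2+\|\xi\|_p^p .$$
For the selfadjoint matrix $\hat x=\begin{pmatrix}0&x\\x^*&0\end{pmatrix}$ we have $|\hat x|=\operatorname{diag}(|x^*|,|x|)$. Hence $W(\hat x;\hat\xi)=2W(x;\xi)$ and $\Delta(\hat x;\hat\xi)=2\Delta(x;\xi)$. In Steps 1–3 we may therefore assume that all the elements are selfadjoint.

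*Step 1. We show that*
$$W(x+\eta;\xi)\lesssim W(x;\xi)+W(x;\eta).\tag{2.1}$$
By homogeneity, assume that the right side is $1$. For $v\in\{\xi,\eta\}$ we then have $\|v\|_p\le1$ and $\||x|^\gamma v\|_2\le1$. Apply complex interpolation to $z\mapsto(|x|+\varepsilon)^{\gamma z}v$ and let $\varepsilon\to0$. This gives
$$\big\||x|^av\big\|_{p/(a+1)}\le1,\qquad 0\le a\le\gamma .$$
The element $Z=(x+\eta)^d\xi$ is a sum of $2^d$ products
$$(x^{a_1}\eta)\cdots(x^{a_{r-1}}\eta)(x^{a_r}\xi),\qquad \sum_i(a_i+1)=d+1.$$
Since $a_1+\sigma\le\gamma$ and $d+1+\sigma=p/2$, Hölder's inequality gives
$$\|Z\|_{p/(d+1)}\le2^d,\qquad \big\||x|^\sigma Z\big\|_2\le2^d.$$
By operator monotonicity of $t^\sigma$ and (F3),
$$|x+\eta|^{2\sigma}\le2(x^2+\eta^2)^\sigma=2(|x|^{2\sigma}+e),\qquad \|e\|_{p/(2\sigma)}\le\|\eta^2\|_{p/2}^\sigma\le1 .$$
Therefore
$$\big\||x+\eta|^\gamma\xi\big\|_2^2=\tau\big(Z^*|x+\eta|^{2\sigma}Z\big)\le2\big\||x|^\sigma Z\big\|_2^2+2\|Z\|_{p/(d+1)}^2\le4^{d+1}.$$
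This proves (2.1).

*Step 2. We show that $\Delta\approx W$.* Let $\ell_s$ and $r_s$ be left and right multiplication by $x+s\xi$ on $L_2(\mathcal M)$. These are commuting selfadjoint operators. For a polynomial $f$, direct differentiation gives
$$\frac{d^2}{ds^2}\,\tau f(x+s\xi)=\int_0^1\big(f''(t\ell_s+(1-t)r_s)\xi\,\big|\,\xi\big)_{L_2}\,dt .$$
By approximation in $C^2$ on a compact interval, this also holds for $f(a)=|a|^p$. For real $a,b$, homogeneity and compactness give
$$\int_0^1|ta+(1-t)b|^{p-2}dt\approx|a|^{p-2}+|b|^{p-2}.$$
Thus $h(s)=\Phi(x+s\xi)$ satisfies $h''(s)+\|\xi\|^p\approx W(x+s\xi;\xi)$.

Applying (2.1) at the base points $x$ and $x+s\xi$ shows that $W(x+s\xi;\xi)\approx W(x;\xi)$ for $|s|\le1$. Since
$$\Delta(x;\xi)=\tfrac12\int_{-1}^1(1-|s|)h''(s)\,ds,$$
we obtain $\Delta(x;\xi)+\|\xi\|^p\approx W(x;\xi)$. Clarkson's inequality says that $\|\xi\|^p\le\Delta(x;\xi)$. Hence $\Delta\approx W$.

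For arbitrary elements, $W(x;\lambda\xi)\le(1+|\lambda|)^pW(x;\xi)$. So (G1) follows from (2.1). It remains to prove (G2) and (G3) with $W$ in place of $\Delta$.

*Step 3. Proof of (G3).* In the commutative case, use the pointwise inequality $|x|\le2|x+w|+|x+2w|$.

By Lagrange interpolation, there are constants $c_j$ such that
$$P(0)=\sum_{j=1}^{n_0}c_jP(j)\tag{2.2}$$
for every vector-valued polynomial $P$ of degree less than $n_0$. If $p$ is even, then $\gamma$ is an integer. Apply (2.2) to $P(s)=(x+sw)^\gamma\xi$ and take $L_2$-norms.

*Step 4. Proof of (G2).* The elements are now arbitrary. For real $s$, let $Y_s=\begin{pmatrix}x&x\\ sw&0\end{pmatrix}$. Keeping only the contribution of the first row, respectively the second column, gives
$$Y_s^*Y_s\ge Y_0^*Y_0,\qquad Y_sY_s^*\ge\operatorname{diag}(xx^*,0)=\tfrac12Y_0Y_0^* .$$
So $H_s=\hat Y_s$ satisfies $H_0^2\le2H_s^2$, and hence $|H_0|^{2\sigma}\le2|H_s|^{2\sigma}$.

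For any vector $v$ in the underlying Hilbert space, apply (2.2) to $P(s)=H_s^dv$. We get
$$\big\||H_0|^\gamma v\big\|\le\sum_j|c_j|\,\big\||H_0|^\sigma H_j^dv\big\|\le\sqrt2\sum_j|c_j|\,\big\||H_j|^\gamma v\big\| .$$
Thus $|H_0|^{2\gamma}\lesssim\sum_j|H_j|^{2\gamma}$ as operators. In particular, $|Y_0|^{2\gamma}\lesssim\sum_j|Y_j|^{2\gamma}$.

The matrix $\Xi_j=\Lambda_j(\zeta,\xi)$ satisfies $\Xi_j^*\Xi_j\ge\operatorname{diag}(\xi^*\xi,0)$. The upper left entry of $|Y_0|^{2\gamma}$ is $2^{\gamma-1}|x|^{2\gamma}$. Consequently,
$$\big\|\xi|x|^\gamma\big\|_2^2\lesssim\sum_j\tau\big(\operatorname{diag}(\xi^*\xi,0)\,|Y_j|^{2\gamma}\big)\le\sum_j\big\|\Xi_j|Y_j|^\gamma\big\|_2^2\le\sum_jW(Y_j;\Xi_j).$$
Since $\Lambda_j'(x,w)=\Lambda_j(x^*,w^*)^*$, the same estimate applied to adjoints controls $\||x^*|^\gamma\xi\|_2^2$. Finally, $\|\xi\|_p\le\|\Xi_1\|_p$. ∎

**Corollary 2.2.** *For all $x,\xi,\eta\in X$ and every contraction $T$ on $X$,*
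$$\Delta(x;Tx-x)\lesssim\operatorname{Re}\langle x-Tx,Jx\rangle,\tag{2.3}$$
$$|\langle\xi,J(x+\eta)-Jx\rangle|\lesssim\Delta(x;\xi)+\Delta(x;\eta).\tag{2.4}$$

*Proof.* Put $b(\xi)=\Phi(x+\xi)-\Phi(x)-\operatorname{Re}\langle\xi,Jx\rangle$. This function is convex and nonnegative, and $b(\xi)+b(-\xi)=2\Delta(x;\xi)$. By (G1) at the base point $x+\xi/2$,
$$\Delta(x;\xi)\lesssim2\Delta(x+\xi/2;\xi/2)=b(\xi)-2b(\xi/2)\le b(\xi).$$
Taking $\xi=Tx-x$ and using $\Phi(Tx)\le\Phi(x)$ proves (2.3).

Convexity also gives
$$\operatorname{Re}\langle\xi,J(x+\eta)-Jx\rangle\le b(\eta+\xi)-b(\eta)\le2\Delta(x;\xi+\eta)\le\Delta(x;2\xi)+\Delta(x;2\eta).$$
Multiply $\xi$ by a suitable unimodular scalar and use (G1) to obtain (2.4). ∎

## 3. The functional calculus: proof of Theorem B(2)

Fix $\pi/2<\theta<\pi$. Let $B=A^{1/2}$ and $P_t=e^{-tB}$. The semigroup $(P_t)$ is bounded analytic. We use the subordination formulas
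$$P_tx=\int_0^\infty h_t(s)T_sx\,ds,\qquad h_t(s)=\frac{t\,e^{-t^2/(4s)}}{2\sqrt\pi\,s^{3/2}},$$
$$Bx=\frac1{2\sqrt\pi}\int_0^\infty(x-T_sx)\,\frac{ds}{s^{3/2}},\qquad x\in D(A).\tag{3.1}$$
Since $h_t$ is a probability density, $P_t$ is contractive. By analyticity, $P_tX\subset D(A)$ and $\|AP_t\|=O(t^{-2})$. Hence $P_ty\to0$ as $t\to\infty$ for $y\in\overline{\operatorname{ran}}\,A$.

Define
$$Q(y;v)=\int_0^\infty\Delta(P_ty;\,tBP_tv)\,\frac{dt}t\in[0,\infty].$$

**Lemma 3.1.** *If $y\in\overline{\operatorname{ran}}\,A$, then $(1-\log2)\|y\|^p\le2Q(y;2y)$.*

*Proof.* Put $u(t)=P_ty$ and $F(t)=\Phi(u(t))$. The function $F$ is $C^1$ on $(0,\infty)$ and decreases from $\|y\|^p$ to $0$. Contractivity of $P_t$ and convexity of $\Phi$ give
$$\Phi\big(u(t)+2tu'(t)\big)\ge\Phi\big(u(2t)+2tu'(2t)\big)\ge F(2t)+2tF'(2t),$$
$$\Phi\big(u(t)-2tu'(t)\big)\ge F(t)-2tF'(t).$$
Adding these inequalities, we find
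$$2\Delta\big(u(t);2tu'(t)\big)\ge\big(F(2t)-F(t)\big)+2tF'(2t)-2tF'(t).$$
Against $dt/t$, the three terms on the right integrate to $-(\log2)\|y\|^p$, $-\|y\|^p$ and $2\|y\|^p$, respectively. ∎

**Lemma 3.2.** *If $m\in H_0^\infty(\Sigma_\theta)$ and $\|m\|_\infty\le2$, then $Q(y;m(A)y)\lesssim\|y\|^p$ for all $y\in X$.*

*Proof.* Fix $t>0$ and put
$$x=P_ty,\qquad\eta=P_{2t}y-x,\qquad\xi=2tBP_{2t}m(A)y .$$
Consider the probability density $\kappa_t(s)=\frac13\min(t^{-2},ts^{-3/2})$ on $(0,\infty)$. We claim that both $\eta$ and $\xi$ have the form
$$v=\int_0^\infty k(s)(T_sx-x)\,ds\qquad\text{with }|k|\lesssim\kappa_t .\tag{3.2}$$

For $\eta$, take $k=h_t$. For $\xi$, write $\xi=g(A)x$, where $g(\lambda)=2t\sqrt\lambda\,e^{-t\sqrt\lambda}m(\lambda)$. Let $\nu=(\theta+\pi/2)/2$. For nonzero $\lambda\in\partial\Sigma_\nu$ we have $(\lambda-A)^{-1}=-\int_0^\infty e^{\lambda s}T_s\,ds$. Thus
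$$g(A)x=\int_0^\infty k(s)T_sx\,ds,\qquad k(s)=-\frac1{2\pi i}\int_{\partial\Sigma_\nu}g(\lambda)e^{\lambda s}\,d\lambda .$$
For some $c=c(\theta)>0$,
$$|k(s)|\lesssim\int_0^\infty t\sqrt r\,e^{-c(t\sqrt r+sr)}\,dr\lesssim\kappa_t(s).$$
Also $\int_0^\infty k(s)\,ds=\frac1{2\pi i}\int_{\partial\Sigma_\nu}g(\lambda)\,d\lambda/\lambda=0$ by Cauchy's theorem. This proves the claim.

Let $v$ be as in (3.2). Using Jensen's inequality with (G1), then (2.3), and finally (3.1), we obtain
$$\begin{aligned}\Delta(x;v)&\lesssim\int_0^\infty\Delta(x;T_sx-x)\,\kappa_t(s)\,ds\\&\lesssim t\int_0^\infty\operatorname{Re}\langle x-T_sx,Jx\rangle\frac{ds}{s^{3/2}}=2\sqrt\pi\,t\operatorname{Re}\langle Bx,Jx\rangle .\end{aligned}$$
Another application of (G1) gives
$$\Delta\big(P_{2t}y;2tBP_{2t}m(A)y\big)=\Delta(x+\eta;\xi)\lesssim t\operatorname{Re}\langle Bx,Jx\rangle=-t\,\frac d{dt}\Phi(P_ty).$$
Integrate against $dt/t$. ∎

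*Proof of Theorem B(2).* Let $m\in H_0^\infty(\Sigma_\theta)$ with $\|m\|_\infty\le1$, let $f\in X$, and put $v=m(A)f\in\overline{\operatorname{ran}}\,A$. Let $K\ge2$; the implicit constants below do not depend on $K$. By Lemma 3.1 and convexity of $Q(v;\cdot)$,
$$\|v\|^p\lesssim Q(v;2v)\le\frac2K\,Q(v;Kv).\tag{3.3}$$
We claim that
$$Q(v;Kv)\lesssim\|v\|^p+K^p\|f\|^p .\tag{3.4}$$

In cases (a) and (b), put
$$y_j=v+jKf,\qquad m_j=\frac{Km}{m+jK},\qquad 1\le j\le n_0 .$$
Then $m_j\in H_0^\infty(\Sigma_\theta)$, $\|m_j\|_\infty\le2$ and $m_j(A)y_j=Kv$. By (G3) with $w=KP_tf$, followed by Lemma 3.2,
$$Q(v;Kv)\lesssim\sum_jQ(y_j;Kv)=\sum_jQ\big(y_j;m_j(A)y_j\big)\lesssim\sum_j\|y_j\|^p .$$
This gives (3.4).

In case (c), Lemma 3.2 applies to the contraction semigroup $e^{-t\tilde A}=\mathrm{id}_{M_2}\otimes T_t$. For $\Lambda\in\mathcal F$, put $Y_\Lambda=\Lambda(v,Kf)$. The functional calculus acts entrywise, so $m(\tilde A)Y_\Lambda=\Lambda(m(A)v,Kv)$. Apply (G2) with
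$$x=P_tv,\qquad w=KP_tf,\qquad\zeta=tBP_tm(A)v,\qquad\xi=KtBP_tv .$$
After integration this gives
$$Q(v;Kv)\lesssim\sum_\Lambda Q\big(Y_\Lambda;m(\tilde A)Y_\Lambda\big)\lesssim\sum_\Lambda\|Y_\Lambda\|^p,$$
and (3.4) follows again.

Combining (3.3) and (3.4) yields
$$\|v\|^p\le\frac{C}{K}\|v\|^p+CK^{p-1}\|f\|^p,\qquad C=C(p,\theta).$$
Take $K=\max(2,2C)$ and absorb the first term on the right. ∎

## 4. R-sectoriality: proof of Theorem B(1)

Let $(\varepsilon_j)_{j\in\mathbb Z}$ be independent and uniformly distributed on the unit circle. For a finitely supported sequence $x=(x_j)$ in $X$, put
$$[x]=\Big(\mathbb E\Big\|\sum_j\varepsilon_jx_j\Big\|^p\Big)^{1/p}.$$
A set of operators is R-bounded with bound $M$ if $[(R_jx_j)]\le M[x]$ for all such $x$ and all choices of $R_j$ in the set.

Fix $x$, and write $S_k=\sum_{j\ge k}\varepsilon_jx_j$. For an integer $l\ge0$, define a linear functional on finitely supported sequences by
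$$\Pi_l(z)=\sum_j\mathbb E\langle\varepsilon_jz_j,JS_{j-l}\rangle .$$

**Lemma 4.1.** *The number $\Pi_0(x)$ is real, and $\Pi_0(x)\ge[x]^p$. Moreover,*
$$|\Pi_l(z)|\lesssim(l+1)\,[z]\,[x]^{p-1}.$$

*Proof.* The function $\alpha\mapsto\mathbb E\Phi(S_{j+1}+e^{i\alpha}\varepsilon_jx_j)$ is constant. Differentiating at $0$ shows that $\mathbb E\langle\varepsilon_jx_j,JS_j\rangle$ is real. By convexity, it is at least $\mathbb E\Phi(S_j)-\mathbb E\Phi(S_{j+1})$. Summing over $j$ proves the first assertion.

By independence, $\mathbb E\langle\varepsilon_jz_j,JS_{j+1}\rangle=0$. Hence (2.4) gives
$$|\Pi_l(z)|\lesssim\sum_j\mathbb E\Delta(S_{j+1};\varepsilon_jz_j)+\sum_j\mathbb E\Delta(S_{j+1};S_{j-l}-S_{j+1}).$$
If $U,V$ are independent and $V$ is symmetric, then $\mathbb E\Delta(U;V)=\mathbb E\Phi(U+V)-\mathbb E\Phi(U)$. So the second sum telescopes to $(l+1)[x]^p$.

For the first sum, put $Z_k=\sum_{j\ge k}\varepsilon_jz_j$. Use (G2) with $w=Z_{j+1}$ and $\zeta=\varepsilon_jx_j$, together with the same identity:
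$$\mathbb E\Delta(S_{j+1};\varepsilon_jz_j)\lesssim\sum_{\Lambda\in\mathcal F}\Big(\mathbb E\Phi\big(\Lambda(S_j,Z_j)\big)-\mathbb E\Phi\big(\Lambda(S_{j+1},Z_{j+1})\big)\Big).$$
This also telescopes, and its sum over $j$ is $\lesssim[x]^p+[z]^p$.

We have shown that $|\Pi_l(z)|\lesssim(l+1)[x]^p+[z]^p$. Rescaling $z$ so that $[z]=[x]$ finishes the proof. ∎

This lemma concerns only the space $X$. Its use of matrices therefore imposes no condition on the semigroup.

*Proof of Theorem B(1).* Fix $\mu$ with $|\mu|=1$ and $\operatorname{Re}\mu>0$. Let $t>0$ and $\rho\ge2$. For a finitely supported sequence $x$ in $D(A)$, put
$$z_j=t\rho^jAx_j,\qquad y_j=\mu x_j+z_j .$$
Contractivity implies $\operatorname{Re}\langle Av,Jv\rangle\ge0$ for $v\in D(A)$. Therefore
$$0\le\sum_{k\in\mathbb Z}\mathbb E\operatorname{Re}\langle t\rho^kAS_k,JS_k\rangle=\sum_{l\ge0}\rho^{-l}\operatorname{Re}\Pi_l(z),$$
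where both series converge absolutely. By Lemma 4.1 and the inequality $[z]\le[x]+[y]$,
$$\begin{aligned}(\operatorname{Re}\mu)[x]^p&\le\operatorname{Re}\Pi_0(\mu x)=\operatorname{Re}\Pi_0(y)-\operatorname{Re}\Pi_0(z)\\&\le|\Pi_0(y)|+\sum_{l\ge1}\rho^{-l}|\Pi_l(z)|\le C_p\big([y]+\rho^{-1}[x]\big)[x]^{p-1}.\end{aligned}$$
Choose $\rho=\max(2,2C_p/\operatorname{Re}\mu)$. Then $[x]\le M[y]$, with $M=2C_p/\operatorname{Re}\mu$.

Write $R(s)=(\mu+sA)^{-1}$. We have proved the R-boundedness inequality for the family $(R(t\rho^j))_{j\in\mathbb Z}$ when no index is repeated. Repetitions do not increase the bound: multiply all the variables attached to the same index by one additional independent unimodular variable, and condition on the original variables. So this family has R-bound at most $M$, for every $t>0$.

Since $sR'(s)=\mu R(s)^2-R(s)$, we have, for $1\le s\le\rho$,
$$R(s\rho^j)=R(\rho^j)+\int_1^\rho\mathbf 1_{\{t\le s\}}\big(\mu R(t\rho^j)^2-R(t\rho^j)\big)\frac{dt}t .$$
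By Minkowski's inequality and the contraction principle, $\{R(s):s>0\}$ has R-bound at most $M+(M+M^2)\log\rho$.

For $\lambda=-\mu/s$ we have $\lambda(\lambda-A)^{-1}=\mu R(s)$. Thus $\lambda(\lambda-A)^{-1}$ is R-bounded on every ray in the open left half-plane. Between two such rays it is bounded and holomorphic, so its values are Poisson averages of its boundary values. It is therefore R-bounded between the rays as well. This proves $\omega_R(A)\le\pi/2$.

If the semigroup is contractive on $\Sigma_\psi$, apply this result to $e^{\pm i\alpha}A$ for $0<\alpha<\psi$. It follows that $\omega_R(A)\le\pi/2-\psi$. Maximal regularity follows from (F2). ∎

## 5. Diffusion semigroups

We first prove contractivity on the optimal sector. The commutative result goes back to Liskevich and Perelmuter [LP], and Kriegler [Kr] treated noncommutative semigroups under additional hypotheses. As in [Kr, Ha2], the argument is a reduction to a two-point inequality.

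**Lemma 5.1.** *A diffusion semigroup is analytic and contractive on $L_p(\mathcal M)$ in the sector $\Sigma_{\pi/2-\phi_p}$, for every $1<p<\infty$.*

*Proof.* For $x\in L_p(\mathcal M)$ with polar decomposition $x=u|x|$, put $x^\sharp=|x|^{p-1}u^*$. We show that, for $T=T_t$,
$$\tau\big((x-Tx)x^\sharp\big)\in\mathcal C:=\{0\}\cup\{z\neq 0:|\arg z|\le\phi_p\}.\tag{5.1}$$
Dividing by $t$ and letting $t\to0$ then shows that $e^{i\alpha}A_p$ is accretive for $|\alpha|<\pi/2-\phi_p$. Since $1+e^{i\alpha}A_p$ is invertible, the lemma follows from the Lumer–Phillips theorem.

The map $x\mapsto x^\sharp$ is continuous. So we may assume that $|x|=\sum_ja_je_j$ is a finite sum, with $a_j>0$ and with orthogonal projections $e_j$ of finite trace. Put $u_j=ue_j$ and $c_{jk}=\tau(T(u_j)u_k^*)$.

Selfadjointness gives $c_{kj}=\overline{c_{jk}}$. Every combination $\sum_kb_ku_k$ with $|b_k|\le1$ is a contraction. Hence
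$$\sum_k|c_{jk}|\le\|Tu_j\|_1\le\tau(e_j).$$
The left side of (5.1) equals
$$\sum_j\Big(\tau(e_j)-\sum_k|c_{jk}|\Big)a_j^p+\frac12\sum_{j,k}\Big(|c_{jk}|(a_j^p+a_k^p)-c_{jk}a_ja_k^{p-1}-\overline{c_{jk}}\,a_ka_j^{p-1}\Big).$$
The first sum is nonnegative. In a term of the second sum, write $c_{jk}=|c_{jk}|e^{i\vartheta}$, $(a_k/a_j)^{p/2}=e^s$ and $r=1-2/p$. That term is
$$2|c_{jk}|(a_ja_k)^{p/2}\big(\cosh s-\cosh(rs+i\vartheta)\big).$$
It belongs to $\mathcal C$ provided that
$$\sqrt{1-r^2}\,|\sinh(rs)\sin\vartheta|+|r|\cosh(rs)\cos\vartheta\le|r|\cosh s .$$
By Cauchy–Schwarz, the left side is at most $(\sinh^2(rs)+r^2)^{1/2}$. This is at most $|r|\cosh s$, because $|\sinh(rs)|\le|r\sinh s|$. Since $\mathcal C$ is a convex cone, (5.1) follows. ∎

*Proof of Theorem A.* Choose an even integer $q$ with $q'<p<q$. By Theorem B(2)(b), both $A_q$ and $A_{q'}$ have a bounded $H^\infty(\Sigma_{3\pi/4})$-calculus.

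For $m\in H_0^\infty(\Sigma_{3\pi/4})$, the operators $m(A_q)$, $m(A_p)$ and $m(A_{q'})$ agree on $\mathcal M\cap L_1(\mathcal M)$. Indeed, they are contour integrals of Laplace transforms of the same semigroup. By interpolation, $A_p$ has a bounded $H^\infty(\Sigma_{3\pi/4})$-calculus.

Lemma 5.1 and Theorem B(1) give $\omega_R(A_p)\le\phi_p$. By (F2), $\omega_H(A_p)=\omega_R(A_p)\le\phi_p$. ∎

The next corollary enlarges the sector $\psi<\pi/2-\pi|1/p-1/2|$ of [JW] to the optimal one. As usual, $\|\sup^+_zx_z\|_p$ denotes the norm of $(x_z)$ in $L_p(\mathcal M;\ell_\infty)$.

**Corollary 5.2.** *For a diffusion semigroup of positive maps, $1<p<\infty$ and $0<\psi<\arccos|1-2/p|$,*
$$\big\|\sup\nolimits^+_{z\in\Sigma_\psi}T_zx\big\|_p\le C\|x\|_p,\qquad x\in L_p(\mathcal M).$$

*Proof.* We use Cowling's argument, as in [JW]. The assertion is trivial on $\ker A_p$. For $x\in\overline{\operatorname{ran}}\,A_p$ and $|\vartheta|<\psi$, Mellin inversion gives
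$$T_{te^{i\vartheta}}x-T_tx=\frac1{2\pi}\int_{\mathbb R}(e^{-\vartheta s}-1)\Gamma(-is)\,t^{is}A_p^{is}x\,ds .$$
The scalar factor is $O(e^{(\psi-\pi/2)|s|})$, uniformly in $t$ and $\vartheta$. Choose $\phi_p<\theta<\pi/2-\psi$. Theorem A gives $\|A_p^{is}x\|_p\le Ce^{\theta|s|}\|x\|_p$.

A family $(c_zy)_z$ with scalars $|c_z|\le1$ has norm at most $\|y\|_p$ in $L_p(\mathcal M;\ell_\infty)$. So the integral has maximal norm at most $C\|x\|_p$. Finally, $\|\sup^+_{t>0}T_tx\|_p\le C\|x\|_p$ by the maximal theorem of Junge and Xu [JX, §5]. ∎

Now let $\mathcal M$ be any von Neumann algebra with a normal faithful state $\varphi$, whose density is $D\in L_1(\mathcal M)$. Let $(T_t)$ be a weak\*-continuous semigroup of normal positive contractions with $\varphi\circ T_t\le\varphi$. By [HJX, Theorem 5.1], the maps
$$D^{1/(2p)}xD^{1/(2p)}\longmapsto D^{1/(2p)}T_t(x)D^{1/(2p)}$$
extend to contractions on $L_p(\mathcal M)$. They form a weakly continuous, hence strongly continuous, semigroup $e^{-tA_p}$.

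**Corollary 5.3.** *In this setting, $\omega_H(A_p)\le\pi/2$ for all $1<p<\infty$. If the semigroup is KMS-symmetric, that is, if $A_2$ is selfadjoint, then $\omega_H(A_p)\le\pi|1/p-1/2|$.*

*Proof.* With these embeddings, the spaces $L_p(\mathcal M)$ form a complex interpolation scale [Ko]. Interpolate Theorem B(2)(b), as in the proof of Theorem A. In the symmetric case, Stein interpolation gives contractivity on the sector of half-angle $\pi/2-\pi|1/p-1/2|$. Apply Theorem B(1) and (F2). ∎

## 6. Proof of Theorem C

By duality we may assume $p>2$. Let $\Omega=(-\frac12,\frac12)$ with Lebesgue measure, and let $\mathbb E$ denote the mean on $\Omega$. We first construct an $L_p$-contraction whose action on mean-zero functions is small in $L_p$ but resembles a shift in $L_2$.

**Lemma 6.1.** *Let $n\ge2$ and $0<\kappa<1$. There are bounded, real, mean-zero, orthonormal functions $\xi_1,\dots,\xi_n$ on $\Omega$ such that the operator*
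$$Nf=\kappa\sum_{r=2}^n\mathbb E(f\xi_r)\,\xi_{r-1}$$
*satisfies $\|N\|_{p\to p}\le\frac12$ and $\|\mathbb E+N\|_{p\to p}\le1$.*

*Proof.* Fix $\delta>0$ with $\kappa(1+\delta)<1$. Consider the following function on $\mathbb C$ and its quadratic Taylor polynomial at $0$:
$$\beta(z)=|1+z|^p-1-p\operatorname{Re}z,\qquad\beta_2(z)=\tfrac p2\big((p-1)(\operatorname{Re}z)^2+(\operatorname{Im}z)^2\big).$$
There is a constant $C=C(p,\delta)$ such that
$$|z|^p\le C\beta(z),\qquad\beta(z)\le(1+\delta)\beta_2(z)+C|z|^p .\tag{6.1}$$
The Legendre transforms with respect to the pairing $\operatorname{Re}(z\bar w)$ are
$$\beta^*(w)=(p-1)\big(|1+w/p|^{p'}-1\big)-\operatorname{Re}w,\qquad\beta_2^*(w)=\frac1{2p}\Big(\frac{(\operatorname{Re}w)^2}{p-1}+(\operatorname{Im}w)^2\Big).$$
The ratio $\beta^*/\beta_2^*$ tends to $1$ at $0$. It tends to $0$ at $\infty$, since $p'<2$. Hence it is bounded by some $M$, and it is at most $1+\delta/2$ outside some annulus $R^{-1}\le|w|\le R$.

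For $\ell>0$ and $0<a<\frac12$, let
$$\xi(t)=\operatorname{sgn}(t)\,(2\ell|t|)^{-1/2}\,\mathbf 1_{\{ae^{-\ell}<|t|<a\}} .$$
Then $\mathbb E\xi=0$ and $\mathbb E\xi^2=1$. Under the probability measure $\xi^2dt$, the variable $\log|t|$ is uniform on an interval of length $\ell$. So, for any $c\in\mathbb C$, the event $R^{-1}\le|c\xi|\le R$ has probability at most $4\ell^{-1}\log R$.

Fix $\ell$ so large that $4M\ell^{-1}\log R\le\delta/2$. Since $\beta_2^*(c\xi)=\xi^2\beta_2^*(c)$, we obtain
$$\mathbb E\beta^*(c\xi)\le(1+\delta)\beta_2^*(c)\qquad\text{for all }c\in\mathbb C\text{ and all }a.\tag{6.2}$$

Choose $0<\epsilon\le\frac12$ with $\kappa^2(1+\delta)^2+C^2\epsilon^p\le1$. As $a\to0$, we have $\|\xi\|_{p'}\le(2a)^{1/p'-1/2}\to0$. We can therefore successively choose functions $\xi_1,\dots,\xi_n$ of this form, with disjoint supports, such that
$$\|N\|_{p\to p}\le\sum_{r=2}^n\|\xi_{r-1}\|_p\|\xi_r\|_{p'}\le\epsilon .$$

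Let $g\in L_p(\Omega)$ have mean zero, and put $g_r=\mathbb E(g\xi_r)$. Apply Young's inequality to $g$ and $\sum_rc_r\xi_r$. By (6.2) and disjointness of the supports,
$$\mathbb E\beta(g)\ge\sum_r\big(\operatorname{Re}(g_r\bar c_r)-(1+\delta)\beta_2^*(c_r)\big).$$
Optimizing over the $c_r$ gives $\sum_r\beta_2(g_r)\le(1+\delta)\mathbb E\beta(g)$. By (6.1),
$$\mathbb E\beta(Ng)\le(1+\delta)\kappa^2\sum_r\beta_2(g_r)+C\epsilon^p\|g\|_p^p\le\mathbb E\beta(g).$$
Both $g$ and $Ng$ have mean zero, so this says that $\|1+Ng\|_p\le\|1+g\|_p$. By homogeneity and continuity, $\mathbb E+N$ is a contraction. ∎

*Construction of the semigroup.* For $n\ge2$, take $N_n$ from Lemma 6.1 with $\kappa=1-1/n$, and set $G_n=1-\mathbb E-N_n$. Then $e^{-sG_n}$ is contractive on $L_p(\Omega)$ for $s\ge0$, and $G_n1=0$. The range of $G_n$ consists of mean-zero functions, so
$$\|G_ne^{-sG_n}\|=\|e^{-s}e^{sN_n}G_n\|\le2e^{-s/2}.$$

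On $L_p(\Omega^k)$, let $G_n^{(j)}$ be $G_n$ acting in the $j$th variable, and put
$$A_{n,k}=\sum_{j=1}^k2^jG_n^{(j)} .$$
The summands commute. By Fubini's theorem, $e^{-tA_{n,k}}$ is contractive and
$$\|tA_{n,k}e^{-tA_{n,k}}\|\le\sum_{j\in\mathbb Z}2^{j+1}t\,e^{-2^{j-1}t}\le C,$$
with an absolute constant $C$.

Let $e^{-tA}$ be the $\ell_p$-direct sum of these semigroups over all $n$ and $k$. It is a $C_0$-semigroup of contractions on a space isometric to $L_p(0,1)$. Since $\sup_{t>0}\|tAe^{-tA}\|<\infty$, it is bounded analytic, so $\omega(A)<\pi/2$. By Theorem B and (F2), $\omega_H(A)=\omega_R(A)\le\pi/2$.

*The lower bound for $\omega_R(A)$.* Suppose that $\omega_R(A)<\pi/2$. Then $\{\lambda(\lambda-A)^{-1}:\lambda\in i\mathbb R\setminus\{0\}\}$ is R-bounded.

Fix $s>0$ and $n$. Let $h$ belong to the span of the functions $\xi_1,\dots,\xi_n$ defining $N_n$, and put $g=(is-G_n)h$. Write $h_j,g_j\in L_p(\Omega^k)$ for these functions of the $j$th variable, and put $\lambda_j=is2^j$. Since $G_n1=0$,
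$$\lambda_j(\lambda_j-A_{n,k})^{-1}g_j=is\,h_j .$$
R-boundedness and Khintchine's inequality give
$$s\,\Big\|\Big(\frac1k\sum_{j=1}^k|h_j|^2\Big)^{1/2}\Big\|_p\le C'\Big\|\Big(\frac1k\sum_{j=1}^k|g_j|^2\Big)^{1/2}\Big\|_p,$$
where $C'$ is independent of $s,n,k$ and $h$. The functions $h$ and $g$ are bounded. Letting $k\to\infty$, the law of large numbers yields
$$s\|h\|_2\le C'\|(is-1+N_n)h\|_2 .$$

Take $\zeta=(1-is)/|1-is|$ and $h=n^{-1/2}\sum_{r=1}^n\zeta^r\xi_r$. Then $\|h\|_2=1$ and $\|N_nh-\zeta h\|_2\le n^{-1}+n^{-1/2}$. Letting $n\to\infty$ gives
$$s\le C'|is-1+\zeta|=C'\big(\sqrt{1+s^2}-1\big)\le C's^2/2 .$$
This is false for small $s$. Hence $\omega_R(A)=\pi/2$, and $A$ fails maximal regularity by (F2). ∎
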